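# Perfect Matchings as IID Factors on Transitive Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which infinite transitive graphs have a perfect matching that is a factor of independent uniform random variables. The only obstruction is one of parity, and it arises only in graphs with two ends. In particular, a Cayley graph of an infinite group has such a matching unless the group has a normal subgroup of odd order with quotient $\mathbb Z$. This answers questions of Lyons and Nazarov and of Bowen, Kun, and Sabok. The main tool is a measurable form of Edmonds' theorem on the matching polytope.

## §1. Introduction.

Call a graph $G=(V,E)$ **transitive** if it is simple, infinite, connected and locally finite, and $\operatorname{Aut}(G)$ acts transitively on $V$. Give its vertices independent uniform $[0,1]$ labels, and let $\Gamma\le\operatorname{Aut}(G)$. A **$\Gamma$-factor perfect matching** is a measurable map from labellings to sets of edges that commutes with $\Gamma$ and whose value is a.s. a perfect matching.

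Lyons and Nazarov (2011) constructed an $\operatorname{Aut}(G)$-factor perfect matching on every bipartite non-amenable Cayley graph. They noted that $\mathbb Z$ has none and asked which Cayley graphs have one. Csóka and Lippner (2017) settled all non-amenable Cayley graphs. Bencs, Hrušková, and Tóth (2021) treated regular bipartite graphs that are non-amenable, unimodular and quasi-transitive. Bowen, Kun, and Sabok (2021) answered the question for all bipartite Cayley graphs, and asked whether every one-ended Cayley graph has a factor perfect matching.

We give the answer for every transitive graph and every transitive group. Write $\partial A$ for the set of edges with exactly one endpoint in $A$.

**Theorem 1.1.** *Let $G$ be a transitive graph and let $\Gamma\le\operatorname{Aut}(G)$ act transitively. Exactly one of the following holds.*

1. *$G$ has a $\Gamma$-factor perfect matching.*
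2. *There are $\gamma\in\Gamma$ and $A\subset V$ such that $\partial A$ is finite and $A\triangle\gamma A$ is finite of odd size.*

*The second alternative can hold only if $G$ has exactly two ends.*

**Corollary 1.2.** *A Cayley graph of an infinite finitely generated group $\Gamma$ has a $\Gamma$-factor perfect matching iff $\Gamma$ has no finite normal subgroup of odd order with quotient $\mathbb Z$.*

When $G$ is bipartite, unimodular and not two-ended, Theorem 1.1 follows from the papers above, and we quote them. All other cases are proved here. Apart from the two-ended graphs, they come from a statement that requires neither independence nor an invariant measure.

**Theorem 1.3.** *Let $G$ be a transitive graph that does not have two ends. Suppose that $G$ is non-bipartite or non-unimodular. Let $\mathcal G$ be a Borel graph all of whose components are isomorphic to $G$, and let $\mu$ be any Borel probability measure on its vertices. Then $\mathcal G$ has a Borel matching that covers $\mu$-almost every vertex.*

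The second hypothesis cannot be dropped: Kun (2021) showed that the conclusion fails when $G$ is a regular tree.

Odd cycles are the main difficulty for arguments with augmenting paths, but in our proof they help. Suppose that a matching of a $d$-regular graph misses few vertices. Near those vertices, we blend it gradually into the constant fractional matching $1/d$. The blend violates the vertex constraints slightly, and odd cycles allow each violation to be corrected locally. The result satisfies the odd-set inequalities of Edmonds (1965). We then round it to a matching that is close to the original one and misses far fewer vertices.

Passing to a limit of matchings with summable changes follows Lyons and Nazarov. Rounding measurable fractional matchings, and mixing with $1/d$ to make room for corrections, are ideas that Bowen, Kun, and Sabok used for bipartite graphs.

In §2, we prove the rounding theorem. We use it in §3 for graphs that do not have two ends, and we treat two-ended graphs in §4. Some questions appear in §5.

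## §2. Rounding Fractional Matchings.

Let $\mathcal G$ be a Borel graph of degree at most $d$ on a standard Borel space $X$, with a Borel probability measure $\mu$. By Kechris, Solecki, and Todorcevic (1999), its edges can be partitioned into $k=2d-1$ Borel matchings. Regard these as involutions $\theta_1,\dots,\theta_k$ of $X$, and let $T$ be their average, acting on measures. Every null set of $\sum_{n\ge0}2^{-n-1}T^n\mu$ is $\mu$-null, so for our purposes we may replace $\mu$ by that measure. Thus we assume that
$$\theta_i\mu\le 2k\mu\qquad(1\le i\le k).\tag{2.1}$$
A similar reduction is used by Grebík (2025). Every null set now lies in a null union of components, and we discard such unions freely.

Let $\rho_x(v)$ be the Radon–Nikodym cocycle, defined for $x,v$ in the same component (see Kechris and Miller 2004, §8). It satisfies $\rho_x(v)=\rho_x(u)\rho_u(v)$ and is at most $2k$ on edges. Think of $\rho=\rho_x$ as a mass on the component of $x$, normalized by $\rho(x)=1$.

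Suppose that $F_x(u,v)\ge0$ is Borel and scales with the normalization, meaning that $F_x=\rho_x(z)F_z$ for $z$ in the component of $x$. The defining property of the cocycle is then the **Mass-Transport Principle**:
$$\int\sum_vF_x(x,v)\,d\mu(x)=\int\sum_vF_x(v,x)\,d\mu(x).\tag{2.2}$$
It also holds for signed $F$ when the sums are absolutely integrable.

For a bounded Borel function $g$ on the edges, put
$$Dg(x):=\sum_{e\ni x}g(e),\qquad \langle g\rangle:=\int Dg\,d\mu,\qquad \|g\|:=\langle|g|\rangle .$$
We also write $g(Z):=\sum_{e\in Z}g(e)$ for a finite set $Z$ of edges. We identify a matching with its indicator, so that $u(M):=1-\langle M\rangle$ is the measure of the unmatched vertices.

Let $\mathcal P$ be the set of Borel functions $y\ge0$ on the edges such that $Dy=1$ and
$$y(\partial S)\ge1\quad\text{for every finite set $S$ of odd size.}\tag{2.3}$$
It suffices to check (2.3) for connected $S$, since an odd set has an odd component.

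To compare $\mathcal P$ with Borel matchings, we need a dual solution that involves no arbitrary choices. The next lemma supplies one. It is a form of the description of blossoms by threshold graphs due to Cygan, Gabow, and Sankowski (2015), and we include a direct proof.

**Lemma 2.1.** *Let $H$ be a finite graph with real edge weights $c$. Suppose that for every vertex $u$, the graph $H-u$ has a perfect matching, and that the maximum weight $\nu$ of such a matching does not depend on $u$. Call these matchings of weight $\nu$ optimal. Let $H_t$ be the spanning subgraph of edges of weight greater than $t$. If $N$ is optimal, then $N\cap H_t$ covers all but exactly one vertex of each component of $H_t$.*

*Proof.* Suppose that $N$ is optimal and misses $u$, and let $e=uv$ be an edge. The symmetric difference of $N$ with an optimal matching that misses $v$ contains an alternating path $P$ from $u$ to $v$. Switching both matchings along $P$ preserves the sum of their weights. Hence $N\triangle P$ is optimal, and it misses $v$.

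For a vertex $x$ of the odd cycle $C:=P+e$, let $N_x$ be the matching that misses $x$, pairs the other vertices of $C$ along $C$, and agrees with $N$ elsewhere. For every edge $f=xx'$ of $C$,
$$c(N_x)+c(N_{x'})=c(C)-c(f)+2c(N\setminus C).$$
The left side is at most $2\nu$, with equality when $f=e$. Therefore every edge of $P$ has weight at least $c(e)$.

Let $B$ be a component of $H_t$, and let $N_1$ be an optimal matching that misses some $u\in B$. Apply the preceding observation repeatedly along a path in $B$. It shows that for every $v\in B$, some optimal matching misses $v$ and differs from $N_1$ only in edges of $B$. In particular, the edge of $N_1$ at each $v\in B\setminus\{u\}$ is an edge of $B$. This proves the assertion for matchings that miss a vertex of $B$.

Now let $N$ be optimal and miss $r\notin B$. Follow the path in $N\triangle N_1$ from $r$ to $u$ until it first meets $B$, at $b$, and call this segment $P$. Its last edge is in $N$, because no edge of $N_1$ leaves $B$. Choose an optimal $N_2$ that misses $b$ and differs from $N_1$ only in edges of $B$. Then $P$ is a component of $N\triangle N_2$, so $N\triangle P$ is optimal and misses $b$. It therefore covers $B\setminus\{b\}$ by edges of $B$, and so does $N$. ∎

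**Proposition 2.2.** *Let $w$ be a bounded Borel function on the edges. If $M$ maximizes $\langle wM\rangle$ among Borel matchings, then $\langle wy\rangle\le\langle wM\rangle$ for all $y\in\mathcal P$.*

*Proof.* On each component, put $W(uv):=w(uv)\big(\rho(u)+\rho(v)\big)$. There is a constant $\kappa$ such that $|W(e)|\le\kappa\rho(v)$ whenever $v\in e$.

In almost every component, no change of finitely many edges turns $M$ into a matching of greater $W$-weight. Indeed, the improving changes can be divided into countably many Borel families, each consisting of vertex-disjoint changes (see the proof of Lemma 7.3 in Kechris and Miller 2004). By (2.2), making all the changes in one family increases $\langle wM\rangle$ unless the vertices involved form a null set.

We first construct vertex potentials. Let $Y$ be a finite subset of a component that contains the partner of each of its matched vertices. Form a graph $H^Y$ from the subgraph induced on $Y$ as follows. Attach a new pendant vertex to each unmatched vertex of $Y$, and then add a vertex $r$ adjacent to all the others. Extend $W$ by $0$ on the new edges.

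The pendant edges and the edges of $M$ in $Y$ form a perfect matching $N$ of $H^Y-r$. No matching of $H^Y$ has greater weight. For $u\ne r$, we get a perfect matching of $H^Y-u$ by rematching the $N$-partner of $u$ to $r$. Define
$$p_Y(u):=W(N)-\max\{W(N'):N'\text{ is a perfect matching of }H^Y-u\}.$$
Then $p_Y(r)=0$, and for $u\neq r$ the number $p_Y(u)$ lies between $0$ and the weight of the $N$-edge at $u$. The weights
$$c_Y(uv):=W(uv)-p_Y(u)-p_Y(v)$$
satisfy the hypothesis of Lemma 2.1, with $\nu=W(N)-\sum_u p_Y(u)$, and $N$ is optimal.

As $Y$ grows, $p_Y$ decreases, because a matching can be extended by edges of $M$ and pendant edges. Let $p:=\inf_Yp_Y$ and $c(uv):=W(uv)-p(u)-p(v)$, so that $c_Y\uparrow c$. These functions are Borel and scale with $\rho$. Moreover, $0\le p(v)\le\kappa\rho(v)$, and $p$ vanishes at unmatched vertices.

Let $a(v)$ be the $c$-weight of the $M$-edge at $v$, or $0$ if $v$ is unmatched. Call $v$ **$t$-exposed** if $a(v)\le t$. Let $B_t(v)$ be the component of $v$ in the graph of edges with $c>t$. We claim that

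> $(*)$ if $b$ is $t$-exposed, then no other vertex of $B_t(b)$ is $t$-exposed; if also $t<0$, then $p\ge-t$ on $B_t(b)$.

Every finite path in $B_t(b)$ lies in $H^Y_t$ for large $Y$, where we use the weights $c_Y$. Since $c_Y\le c$, no $t$-exposed vertex is covered by $N\cap H^Y_t$. Lemma 2.1 therefore gives the first assertion. For the second, suppose that $p(v)<-t$ for some $v\in B_t(b)$. Then $c_Y(rv)>t$ for large $Y$. So $r$ and $b$ are two uncovered vertices in one component of $H_t^Y$, contrary to the lemma.

It follows from $(*)$ that $M$ restricts to a perfect matching of $B_t(b)\setminus\{b\}$. Indeed, each vertex $v$ of this set has $a(v)>t$. It is matched, since $a(v)>0$ if $t\ge0$ and $p(v)>0$ if $t<0$. Its partner has the same value of $a$, so it lies in the same set.

We now compare $y$ with $M$. Put
$$\chi_t(v):=\mathbf 1_{\{a(v)\le t\}},\qquad q_t(v):=\sum_{e\ni v,\ c(e)\le t}y(e).$$
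Let $I(v)$ be the set of $t$ for which $B_t(v)$ has at least two vertices and contains a $t$-exposed vertex. Denote that vertex by $b_t(v)$. If $t\in I(v)$, then $|t|\le\kappa\rho(v)$. For $t\ge0$ this holds because some edge at $v$ has $t<c(e)\le W(e)$, and for $t<0$ it follows from $(*)$.

If $t\notin I(v)$, then $\chi_t(v)=0$ or $q_t(v)=1$. Since $Dy=1$, we obtain
$$\sum_{e\ni v}\big(y(e)-M(e)\big)c(e)=\int_{\mathbb R}\big(\chi_t(v)-q_t(v)\big)\,dt\le\int_{I(v)}\big(\chi_t(v)-q_t(v)\big)\,dt.\tag{2.4}$$

We apply (2.2) twice. First, let $v$ send mass $dt$ to $b_t(v)$ for each $t\in I(v)$. In its own normalization, $x$ sends at most $2\kappa$ and receives $\int_{I(x)}\chi_t(x)\,|B_t(x)|\,dt$. Hence for a.e. $x$ and a.e. $t\in I(x)$ with $\chi_t(x)=1$, the set $B:=B_t(x)$ is finite. It is then odd, and all edges of $\partial B$ have $c\le t$. Thus (2.3) gives
$$\sum_{v\in B}q_t(v)\ge y(\partial B)\ge1 .$$

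Second, let $v$ send mass $q_t(v)\,dt$ to $b_t(v)$ for each $t\in I(v)$. Then $x$ sends $\int_{I(x)}q_t(x)\,dt$ and receives at least $\int_{I(x)}\chi_t(x)\,dt$. With $g:=y-M$, we conclude from (2.4) that
$$\int\sum_{e\ni x}g(e)c(e)\,d\mu(x)\le0,$$
where $c$ is computed from $\rho_x$.

Finally, $c(xv)$ is the sum of $w(xv)\rho(x)-p(x)$ and the same expression with $x$ and $v$ interchanged. By (2.2), the last integral equals $2\langle wg\rangle-2\int p\,Dg\,d\mu$. The second term vanishes, because $Dg$ is the indicator of the unmatched vertices. ∎

We use the variational principle of Ekeland (1974) to produce maximizers. It says that if $J$ is continuous and bounded below on a nonempty complete metric space and $\eta>0$, then some point $M$ satisfies $J(M)\le J(N)+\eta\operatorname{dist}(M,N)$ for all $N$.

**Corollary 2.3.** *Let $M_0$ be a Borel matching, $y\in\mathcal P$ and $\delta>0$. There is a Borel matching $M$ with $u(M)\le\delta$ and $\|M-M_0\|\le3\|y-M_0\|$.*

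*Proof.* The Borel matchings, modulo null sets, are complete under $\|\cdot\|$. For a Borel function $z$ from the edges to $[0,1]$, let
$$J(z):=\frac3\delta\big(1-\langle z\rangle\big)+\|z-M_0\| .$$
Ekeland's principle gives a Borel matching $M$ that minimizes $z\mapsto J(z)+\frac12\|z-M\|$ among Borel matchings. Since $M_0$ and $M$ take only the values $0$ and $1$, this function is a constant minus $\langle wz\rangle$, where $w:=3/\delta+2M_0+M-3/2$. By Proposition 2.2,
$$\frac3\delta u(M)+\|M-M_0\|\le J(y)+\tfrac12\|y-M\|\le\tfrac32\|y-M_0\|+\tfrac12\|M-M_0\| .$$
Both conclusions follow, as $\|y-M_0\|\le2$. ∎

## §3. Perfect Matchings.

The following criterion does not require transitivity.

**Theorem 3.1.** *Let $\mathcal G$ be a $d$-regular Borel graph with these properties.*

(a) *Every finite connected set $S$ of odd size at least $3$ has $|\partial S|>d$.*

(b) *For each $n$, the finite connected sets $S$ with $|\partial S|\le n$ have bounded size.*

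(c) *There is $L<\infty$ such that every bounded Borel function $f$ on the vertices equals $Dg$ for some Borel $g$ with $\sup|g|\le L\sup|f|$.*

*Then for every Borel probability measure $\mu$, some Borel matching covers $\mu$-almost every vertex.*

*Proof.* We may assume (2.1). The main step is to prove that

> $(**)$ for every $\epsilon>0$, there is $\delta>0$ such that each Borel matching $M$ with $u(M)\le\delta$ satisfies $\|y-M\|\le\epsilon$ for some $y\in\mathcal P$.

Fix $\lambda\in(0,1)$. By (b), there is $s$ such that every finite connected $S$ with $|\partial S|<2d/\lambda$ has at most $s$ vertices. Let $R$ be a large integer, to be chosen in terms of $\lambda,s,d,L$ only. Let $U$ be the set of unmatched vertices, and define
$$\varphi(v):=(1-\lambda)\min\{1,\operatorname{dist}(v,U)/R\},\qquad z_v:=\varphi(v)M+\frac{1-\varphi(v)}d .$$
Thus $z_v$ is a function on edges, and $Dz_v(v)=1$ because $\varphi$ vanishes on $U$.

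Put $z(uv):=\big(z_u(uv)+z_v(uv)\big)/2$. Since $\varphi$ is $1/R$-Lipschitz, $|1-Dz|\le d/R$. By (c), there is a Borel $y$ with
$$Dy=1,\qquad \sup|y-z|\le Ld/R .$$
Since $z\ge\lambda/d$, we have $y\ge\lambda/(2d)$ for large $R$.

We check (2.3) for a connected odd set $S$. It holds if $|S|=1$ or $|\partial S|\ge2d/\lambda$. Otherwise $3\le|S|\le s$. Choose $v\in S$, taking $v\in U$ if $S$ meets $U$. Either $\varphi(v)=0$ or, by parity, $M$ meets $\partial S$. In both cases, (a) gives
$$z_v(\partial S)\ge\varphi(v)+\big(1-\varphi(v)\big)\frac{d+1}d\ge1+\frac\lambda d .$$
On each of the fewer than $2d/\lambda$ edges of $\partial S$, we have $|y-z_v|\le(s+Ld)/R$. Hence $y(\partial S)\ge1$ for large $R$, and $y\in\mathcal P$.

At vertices farther than $R$ from $U$, we have $D|y-M|\le d(\lambda+Ld/R)$. Elsewhere, $D|y-M|\le2$. By (2.1), therefore,
$$\|y-M\|\le d(\lambda+Ld/R)+2(1+2k^2)^R\,u(M).$$
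Choosing $\lambda$, then $R$, then $\delta$ proves $(**)$.

Now take $\delta_n\downarrow0$ corresponding to $\epsilon=2^{-n}$. By (a), the constant $1/d$ lies in $\mathcal P$, so Corollary 2.3 gives a matching $M_1$ with $u(M_1)\le\delta_1$. Given $M_n$ with $u(M_n)\le\delta_n$, apply $(**)$ and then Corollary 2.3. We obtain $M_{n+1}$ with
$$u(M_{n+1})\le\delta_{n+1},\qquad\|M_{n+1}-M_n\|\le3\cdot2^{-n}.$$
These matchings converge to a Borel matching $M$ with $u(M)=0$. ∎

To verify the hypotheses, we need two known facts about cuts. A **bond** of a connected graph is a finite nonempty set $\partial T$ such that $T$ and its complement are both connected. Every finite set of the form $\partial S$ is a disjoint union of bonds.

**Lemma 3.2.** *Let $G$ be transitive of degree $d\ge3$.*

(i) *Every finite nonempty set $S$ has $|\partial S|\ge d$. Unless $G$ has an $\operatorname{Aut}(G)$-invariant perfect matching, equality holds only when $|S|=1$.*

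(ii) *For each $n$, there are only finitely many bonds with at most $n$ edges, up to automorphisms.*

Part (i) is proved in Section 2 of Csóka and Lippner (2017). Part (ii) is in Thomassen and Woess (1993) and follows from a short induction. In any connected graph, a bond through an edge $e$ either equals $\{e\}$, when $e$ is a bridge, or contains a second edge of a fixed cycle through $e$. In the latter case, deleting $e$ leaves a smaller bond of $G-e$.

Recall that $G$ is **unimodular** if $|\operatorname{Stab}(u)v|=|\operatorname{Stab}(v)u|$ for all vertices $u,v$, where stabilizers are taken in $\operatorname{Aut}(G)$. It suffices to check this for neighbors. Recall also that a transitive graph has one, two or infinitely many ends, and in the last case is non-amenable (Soardi and Woess 1990).

*Proof of Theorem 1.3.* Since $G$ is not the line, its degree $d$ is at least $3$. There are finitely many orbits of directed edges, and balls of some fixed radius distinguish them. Thus every $\operatorname{Aut}(G)$-invariant set of directed edges transfers to a Borel set in $\mathcal G$. In particular, we are done if $G$ has an invariant perfect matching. Otherwise, Lemma 3.2(i) gives (a).

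If $G$ is non-amenable, then (b) is immediate. If $G$ has one end and $S$ is finite and connected, add to $S$ all finite components of its complement. The boundary of the resulting finite set is a bond contained in $\partial S$. So (b) follows from Lemma 3.2(ii).

It remains to prove (c). Suppose that $G$ is not bipartite. For some odd $\ell$, every vertex $x$ starts a closed walk of length $\ell$. Assign the values $\frac12,-\frac12,\dots,\frac12$ to the steps of such a walk, adding them when an edge is repeated, and average over all such walks from $x$. This gives a function $g_x$ with $Dg_x=\mathbf 1_{\{x\}}$. It is bounded by $\ell$ and supported within distance $\ell$ of $x$. Take $g:=\sum_xf(x)g_x$.

Suppose instead that $G$ is not unimodular. Then some orbit of directed edges has out-degree $\alpha$ and in-degree $\beta<\alpha$ at every vertex. It contains no edge in both directions. Write $u\to v$ for its members. The operator
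$$Qf(v):=\frac1\alpha\sum_{u\to v}f(u)$$
has norm at most $\beta/\alpha<1$ on bounded Borel functions. Put $f':=\sum_{n\ge0}(-Q)^nf$. Let $g(uv):=f'(u)/\alpha$ when $u\to v$, and let $g$ vanish on the other edges. Then $Dg=f'+Qf'=f$.

Theorem 3.1 now applies. ∎

**Theorem 3.3.** *Every transitive graph $G$ that does not have two ends has an $\operatorname{Aut}(G)$-factor perfect matching.*

*Proof.* Let $X$ be the standard Borel space of isomorphism classes $[G,v,\omega]$, where $v$ is a root and $\omega:V\to[0,1]$ is injective. Join two classes when they differ by moving the root to a neighbor, and call this graph $\mathcal G$. Let $\mu$ be the law of $[G,v,\omega]$ for IID uniform labels; it does not depend on $v$.

For each $\omega$, the map $v\mapsto[G,v,\omega]$ is an isomorphism from $G$ onto a component of $\mathcal G$. A Borel matching that covers almost every point of $X$ therefore pulls back to an $\operatorname{Aut}(G)$-factor perfect matching. By Theorem 1.3, we may assume that $G$ is bipartite and unimodular.

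If $G$ is non-amenable, we use Corollary 3 of Bencs, Hrušková, and Tóth (2021): every connected, unimodular, quasi-transitive, non-amenable, regular bipartite graph has an $\operatorname{Aut}(G)$-factor perfect matching.

If $G$ is amenable, then it has one end. The graph $\mathcal G$ is measure-preserving by unimodularity. It is hyperfinite by the usual construction from random translates of Følner sets, which uses only IID labels (see Benjamini, Lyons, Peres, and Schramm 1999, §5). Corollary 1.2 of Bowen, Kun, and Sabok (2021) states that every regular, one-ended, hyperfinite, measure-preserving Borel graph without odd cycles has a measurable perfect matching. This finishes the proof. ∎

## §4. Two Ends.

We begin with the obstruction, which extends the one found by Lyons and Nazarov for $\mathbb Z$ and by Bowen, Kun, and Sabok for its extensions by groups of odd order.

Suppose that $A$ and $A'$ have finite boundaries and finite symmetric difference. Then every perfect matching $M$ satisfies
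$$|M\cap\partial A|+|M\cap\partial A'|\equiv|A\triangle A'|\pmod2 .\tag{4.1}$$
On the group of automorphisms $\gamma$ for which $A\triangle\gamma A$ is finite, the **flux**
$$\iota(\gamma):=|\gamma A\setminus A|-|A\setminus\gamma A|$$
is a homomorphism to $\mathbb Z$. It is unchanged by finite modifications of $A$. If $\gamma$ fixes a vertex, then it preserves all balls about that vertex, whence $\iota(\gamma)=0$. Consequently, an automorphism with non-zero flux has no finite orbit.

**Lemma 4.1.** *The two alternatives of Theorem 1.1 exclude each other.*

*Proof.* Suppose that both hold, and let $M(\omega)$ be the factor. The flux of $\gamma$ is odd, so $\gamma^2$ has no finite orbit on $V$ and acts ergodically on the labellings. By (4.1), the function $(-1)^{|M(\omega)\cap\partial A|}$ changes sign under $\gamma$. It is thus invariant under $\gamma^2$ and not a.s. constant, a contradiction. ∎

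From now on, $G$ has two ends and $\Gamma$ is transitive. We recall the standard structure of this situation (compare Wall 1967). Fix $A$ with finite boundary such that $A$ and $V\setminus A$ are infinite. Every set with finite boundary differs by a finite set from one of $\varnothing$, $V$, $A$, $V\setminus A$.

Let $\Gamma^+$ be the subgroup of $\Gamma$ on which the flux is defined. It has index at most $2$, and conjugation by an element outside $\Gamma^+$ negates the flux. Hence $K:=\ker\iota$ is normal in $\Gamma$.

The orbits of $K$ are finite. To see this, let $Z$ be a finite connected set containing all endpoints of $\partial A$. Suppose that $\gamma\in\Gamma^+$ and $\gamma Z\cap Z=\varnothing$. Intersect the side of the cut $\partial A$ that avoids $\gamma Z$ with the side of $\partial(\gamma A)$ that avoids $Z$. The intersection has empty boundary, so it is empty. Both $A\cap\gamma A$ and $V\setminus(A\cup\gamma A)$ are infinite, so $A$ and $\gamma A$ are nested. They are distinct, and thus $\iota(\gamma)\ne0$. Therefore every element of $K$ maps $Z$ to a set that meets $Z$.

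Call the orbits of $K$ **blocks**. They are permuted transitively by $\Gamma$ and so have a common size $m$. Since $\Gamma^+$ has at most two orbits on $V$, we have $\Gamma^+=\langle\gamma\rangle K$ for some $\gamma$ with non-zero flux. The edges between any two distinct blocks form a regular bipartite graph, since $K$ is transitive on each block.

Suppose that $\Gamma^+$ is transitive. Then the blocks can be listed as $B_i:=\gamma^iB_0$ for $i\in\mathbb Z$, and $\Gamma$ acts on the indices by translations and possibly reflections. Say that the vertices of $B_i$ have **height** $i$. Let $h\ge1$ be the largest difference of heights along an edge. Define
$$A_i:=\bigcup_{j\le i}B_j,\qquad C_i:=\partial A_i ,$$
and let $W_i$ be the set of edges with an endpoint of height in $[i-h,i+h]$.

**Lemma 4.2.** *Suppose that $\Gamma^+$ is transitive, $m$ is even, and $G$ has no $\Gamma$-invariant perfect matching. There are a nonempty $\Gamma$-invariant set $\mathcal M$ of perfect matchings and an integer $n$ with the following property. If $M,M'\in\mathcal M$ and $j-i\ge n$, then some perfect matching agrees with $M$ on $W_i$ and with $M'$ on $W_j$.*

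*Proof.* Since $m\ge2$, the graph is not the line, so $d\ge3$. Choose a perfect matching between $B_i$ and $B_{i+h}$ for every $i$. This partitions $V$ into $mh$ bi-infinite paths, which we call **lines**. Each line crosses $C_0$ once. By taking alternate edges on each line, we obtain perfect matchings that use any prescribed subset of these $mh$ crossing edges.

*The class $\mathcal M$.* If $G$ is not bipartite, let $\mathcal M$ consist of the perfect matchings that meet $C_0$ in an even number of edges. This set is nonempty. By (4.1), its members meet every $C_l$ evenly, so it is invariant.

If $G$ is bipartite, let $\sigma:V\to\{\pm1\}$ be a proper coloring. For a function $g$ on the edges, put
$$\Phi_l(g):=\sum_{uv\in C_l,\ u\in A_l}\sigma(u)g(uv).$$
Then $\Phi_l(g)-\Phi_{l-1}(g)=\sum_{v\in B_l}\sigma(v)Dg(v)$. Let $y_0$ be the function with $Dy_0=1$ that is constant on the edges of height difference $h$ and zero on the others. For a perfect matching $M$, the number $\Phi_l(M-y_0)$ does not depend on $l$. Let $\mathcal M$ consist of those $M$ for which it is zero. This set is invariant, since $y_0$ is.

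To see that it is nonempty, let $n_\pm$ count the vertices with height in $(-h,0]$ and $\sigma=\pm1$. The matchings along lines realize every integer in $[-n_-,n_+]$ as a value of $\Phi_0$. Also $\Phi_0(y_0)=(n_+-n_-)/2$, which is an integer because $n_++n_-=mh$ is even.

*Interpolation.* Let $\lambda:=1/(4|W_0|)$. Let $R$ be a large integer and put $n:=R+4h+1$. Implied constants below do not depend on $R,M,M',i,j$.

Write $\mathbf 1_l$ for the indicator of the edges with both endpoints above height $l$. Let $\Delta:=M'-M$ and $f_l:=D(\mathbf 1_l\Delta)$. Since $D\Delta=0$, the function $f_l$ is supported on heights in $(l,l+h]$, and its values lie in $\{0,\pm1\}$. In the bipartite case, $\sum_v\sigma(v)f_l(v)=\Phi_l(\Delta)=0$.

Alternating signs along a walk of length $\ell$ from $u$ to $v$ give a function $g$ with $Dg=\mathbf 1_{\{u\}}-(-1)^\ell\mathbf 1_{\{v\}}$. Hence, in both cases, $f_l=Dg_l$ for some finitely supported $g_l$. Up to translation, there are only finitely many possible $f_l$. We may therefore take $g_l$ uniformly bounded and supported within bounded distance of $B_l$.

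With sums over $i+h<l\le i+h+R$, define
$$s:=\frac1R\sum_l\mathbf 1_l,\qquad y:=\frac\lambda d+(1-\lambda)\Big((1-s)M+sM'-\frac1R\sum_lg_l\Big).$$
Then $Dy=1$, and $R^{-1}\sum_lg_l=O(1/R)$ uniformly. Thus $y\ge\lambda/(2d)$ for large $R$. Also $s=0$ on $W_i$ and $s=1$ on $W_j$.

*Odd sets.* We show that $y$ satisfies (2.3). In the bipartite case this is automatic, since $y(\partial S)\ge|\sum_{v\in S}\sigma(v)|$. So suppose that $G$ is not bipartite. We need only consider odd $S$ with $|\partial S|<2d/\lambda$.

As $|M\cap\partial S|$ is odd, some bond $\partial T\subseteq\partial S$ meets $M$ in an odd number of edges. The set $T$ differs by a finite set from one of $\varnothing,V,A_0,V\setminus A_0$, whose boundaries meet both $M$ and $M'$ evenly. By (4.1), $M'$ also meets $\partial T$ oddly, and $T$ is not a union of blocks.

If $T$ or its complement is a single vertex, then $y(\partial T)=1$. Otherwise, we claim that $|\partial T|>d$. When $T$ is finite or cofinite, this is Lemma 3.2(i). In the remaining case, choose $k\in K$ with $T':=kT\ne T$. The sets $T\setminus T'$ and $T'\setminus T$ are finite and of equal size, because $k$ preserves every block. Hence both are nonempty. Counting edges gives
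$$2|\partial T|=|\partial(T\setminus T')|+|\partial(T'\setminus T)|+2e_0,$$
where $e_0$ is the number of edges from $T\cap T'$ to $V\setminus(T\cup T')$.

If $|\partial T|\le d$, then Lemma 3.2(i) forces $e_0=0$ and $|T\triangle T'|=2$. Every line must then pass through $T\triangle T'$, so $m=2$ and $h=1$. There are no edges within blocks, since they would form an invariant perfect matching. Thus $G$ is bipartite, contrary to assumption. This proves the claim.

By Lemma 3.2(ii), the bond $\partial T$ has bounded diameter, so $s$ varies by $O(1/R)$ on it. For large $R$, therefore,
$$y(\partial S)\ge y(\partial T)\ge\lambda\frac{d+1}d+(1-\lambda)-O(1/R)\ge1 .$$

*Rounding.* By the theorem of Edmonds (1965), a function $y\ge0$ on the edges of a finite graph is a convex combination of matchings iff $Dy\le1$ and the edges inside each odd set $S$ have total weight at most $(|S|-1)/2$. These conditions follow from $Dy=1$ and (2.3) when we restrict our $y$ to the edges with an endpoint of height in $[i-h,j+h]$.

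We obtain a random matching $N$ of these edges with marginals $y$. It a.s. covers every vertex with height in that interval. The probability that it disagrees with $M$ on $W_i$ or with $M'$ on $W_j$ is at most
$$2|W_0|\big(\lambda+O(1/R)\big)<1 .$$
Take an outcome with no such disagreement, and extend it by $M$ below and by $M'$ above. ∎

*Proof of Theorem 1.1.* By Lemma 4.1 and Theorem 3.3, it remains to show that one of the alternatives holds when $G$ has two ends. The labels are a.s. distinct, so they order the vertices and hence the finite sets of edges. Whenever we choose among finitely many finite sets of edges, we take the first in this order.

Suppose that $\Gamma^+$ is not transitive. Some edge joins blocks $B,B'$ lying in its two different orbits. Choose $\tau\in\Gamma$ with $\tau B=B'$. Then $\tau\notin\Gamma^+$, and $\tau$ commutes with $\tau^2$, so $\iota(\tau^2)=-\iota(\tau^2)=0$. Thus $\tau$ interchanges $B$ and $B'$. The pairs $\{\gamma^iB,\gamma^iB'\}$ therefore form a $\Gamma$-invariant pairing of all blocks. The edges between the two blocks of a pair form a finite regular bipartite graph of positive degree. Choosing a perfect matching in each gives a factor.

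Suppose that $\Gamma^+$ is transitive. If $m$ is odd, then $|A_0\triangle\gamma A_0|=m$ and the second alternative holds. Let $m$ be even. An invariant perfect matching is itself a factor, so we may assume that Lemma 4.2 applies, with $n>4h$.

Mark $i$ if $B_i$ contains the largest label among the vertices of height in $[i-n,i+n]$. Marks are more than $n$ apart and a.s. unbounded in both directions. At each mark $i$, choose one of the finitely many sets $M\cap W_i$ with $M\in\mathcal M$. Between consecutive marks, Lemma 4.2 shows that the vertices not yet covered induce a finite graph with a perfect matching. Choose one such matching. The union of all the chosen sets is a perfect matching, and the rule commutes with $\Gamma$. ∎

*Proof of Corollary 1.2.* Suppose that $\Gamma$ maps onto $\mathbb Z$ with kernel of odd order. Let $A$ be the preimage of the non-positive integers, and let $\gamma$ map to $1$. Then the second alternative of Theorem 1.1 holds.

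Conversely, suppose that there is no $\Gamma$-factor perfect matching. The preceding proof shows that the Cayley graph has two ends, $\Gamma^+$ is transitive, and $m$ is odd. Since $\Gamma$ acts freely, $\Gamma=\Gamma^+$ and $|K|=m$. Thus $K$ has odd order and $\Gamma/K\cong\mathbb Z$. ∎

## §5. Open Questions.

The factors built in §4 are finitary: each edge a.s. determines its status from finitely many labels. The limit in Theorem 3.1 gives no such guarantee. Can the factor in Theorem 1.1 always be taken finitary?

Theorem 1.3 fails for regular trees. For which bipartite non-amenable unimodular transitive graphs does its conclusion hold?

Finally, one can ask for a partition of all the edges into perfect matchings. Whether the $d$-regular tree, $d\ge3$, has such a partition as a factor of IID appears to be open; see Lyons (2017) and Bencs, Hrušková, and Tóth (2021).
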